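# The Bloch spectrum determines every closed orientable Riemannian surface of genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable surface of genus at least two, with an arbitrary smooth metric, is determined up to isometry by its magnetic ground state energy near zero flux. It is also determined by the unlabelled set of spectra of its Laplacians twisted by flat unitary line bundles. This settles the twisted isospectrality question of Cornelissen and Peyerimhoff for surfaces. Both statements fail in genus one.

## 1. Introduction

All surfaces are closed, connected and orientable, and carry a smooth Riemannian metric. Identify $E=H^1(M,\mathbb R)$ with the harmonic 1-forms, and put $\Lambda=H^1(M,\mathbb Z)$ and $H=H_1(M,\mathbb Z)$. For $\alpha\in E$, the spectrum of $(d+i\alpha)^*(d+i\alpha)$, with multiplicities, depends only on the character
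$$\chi(h)=\exp\Big(i\int_h\alpha\Big),\qquad \chi\in T=E/2\pi\Lambda .$$
Write $\Delta_\chi$ for this operator, $\operatorname{Spec}(M,\chi)$ for its spectrum, and $\lambda_M(\alpha)$ for its lowest eigenvalue. The map $\chi\mapsto\operatorname{Spec}(M,\chi)$ is the *Bloch spectrum*.

### Previous results

The ordinary spectrum does not determine a surface, even a hyperbolic one [V, S]. For quantum graphs, Rueckriemen [R] showed that the Bloch spectrum determines the Albanese torus, and determines planar 3-connected graphs completely. For surfaces, the best results I know are the following.

* The Hessian of $\lambda_M$ at $0$ is proportional to the Hodge inner product [KS]. Colbois, Provenzano and Savo [CPS] combined this fact with Torelli's theorem: two metrics on a surface with the same function $\lambda$ have the same **area and conformal class**. Hence hyperbolic metrics are distinguished from one another; see also [Ra]. They need only a countable sample of $\lambda$ along finitely many lines, the *ground state spectrum*, and they ask whether it determines the metric.
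* Cornelissen and Peyerimhoff [CP] detect isometry by twisted spectra when the two manifolds **finitely cover a common orbifold** and satisfy a homological condition. They call two oriented manifolds *twisted isospectral* if some bijection between the unitary representations of their fundamental groups preserves the twisted spectra. Their "most pressing" open question is whether twisted isospectral manifolds with large fundamental group are isometric. For surfaces, large means genus at least two.

### New results

**Theorem 1.** *Let $M,M'$ have genus $g\ge2$, and let $A:\Lambda\to\Lambda'$ be an isomorphism preserving the intersection form up to sign. If $\lambda_M(\alpha)=\lambda_{M'}(A\alpha)$ for all $\alpha$ near $0$, then $A$ or $-A$ is induced by an isometry $M'\to M$.*

The next theorem assumes no correspondence between the characters.

**Theorem 2.** *Let $M$ have genus $g\ge2$ and let $M'$ be any surface. Suppose that for every $\chi$ in a subset of $T$ of positive measure there is some $\chi'\in T'$ with $\operatorname{Spec}(M,\chi)=\operatorname{Spec}(M',\chi')$. Then $M$ and $M'$ are isometric.*

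**Corollary 3.** *Twisted isospectral surfaces of genus at least two are isometric.*

*Proof.* By Weyl's law the bijection preserves rank times area. Taking the minimum over all representations shows that the areas agree. Thus characters correspond to characters, and Theorem 2 applies. ∎

In high dimensions the question of [CP] has a negative answer for a soft reason: multiply a hyperbolic surface by Schueth's simply connected isospectral manifolds [Sch].

**Theorem 4.** *There are two smooth non-isometric metrics on the 2-torus, arbitrarily $C^\infty$-close to a flat metric, which have the same spectrum for every $\chi$.*

So the question of [CPS], as posed for $g\geq1$, has a negative answer. For $g\ge2$ the answer is positive when $\lambda$ is known on a neighbourhood of $0$. I do not decide whether finitely many lines suffice for $g\ge2$. Theorems 1 and 2 assume no curvature condition, analyticity or genericity.

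### Method

The starting point is the idea of [R]: vary the flux, sort the trace formula by homology class, and use positivity of the leading terms to exclude cancellation. Here the sorting makes the relation "same spectrum" algebraic in $(\chi,\chi')$. The positive leading terms come from the zeros of holomorphic 1-forms.

Two other ideas are borrowed. Fourier coefficients are read off at double points of a complex dispersion relation, as for Fermi curves [FKT]. Stationary phase is applied to harmonic phases, as in the two-dimensional Calderón problem [B, GT]. Standard facts on curves and Jacobians are in [ACGH].

## 2. Preliminaries

Orient $M$, and let $V$ be its space of holomorphic 1-forms. For $m\in E$ define $\omega_m\in V$ by $2\pi i\,m=\omega_m-\bar\omega_m$. Fix $p_0\in M$. For $m\in\Lambda$ and a smooth 2-form $\nu$, put
$$e_m(p)=\exp\Big(2\pi i\int_{p_0}^pm\Big),\qquad \hat\nu(m)=\int_Me_m\,\nu .$$

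Let $p$ be a simple zero of $\omega\in V$. In a coordinate $z=x+iy$ centred at $p$, write $\omega=(cz+\cdots)dz$ and $\nu=\rho\,dx\wedge dy$. The number $[\nu/\omega]_p=\rho(p)/|c|$ is independent of the coordinate. A nondegenerate critical point of a harmonic phase has signature zero, so stationary phase gives
$$\hat\nu(m)=\pi\sum_{\omega_m(p)=0}e_m(p)\,[\nu/\omega_m]_p+O(|m|^{-2}).\tag{1}$$
This is uniform when $\omega_m/|m|$ stays in a compact set of forms with simple zeros.

For any nonzero $\omega\in V$, recurrence of linear flows on tori gives $t_j\to\infty$ and $m_j\in\Lambda$ with
$$\omega_{m_j}-t_j\omega\to0,\qquad e_{m_j}(p)\to1\ \text{ at every zero $p$ of }\omega .\tag{2}$$
Suppose the zeros of $\omega$ are simple, and fix $k\in\Lambda$. The zeros of $\omega_{m_j+k}$ lie within $O(1/t_j)$ of those of $\omega$, and $e_{m_j+k}$ changes by $O(1/t_j)$ between corresponding zeros. Therefore
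$$t_j\,\hat\nu(m_j+k)\longrightarrow\pi\sum_{\omega(p)=0}e_k(p)\,[\nu/\omega]_p.\tag{3}$$

Let $X+iY$ be a period matrix. On the Jacobian consider the function
$$\|\vartheta\|^2(z)=(\det Y)^{1/2}e^{-2\pi\,\operatorname{Im}z\cdot Y^{-1}\operatorname{Im}z}\,|\vartheta(z)|^2 .$$
Unfolding the theta series turns each Fourier coefficient into a Gaussian integral. The coefficient at $(k,l)\in\mathbb Z^{2g}$ is
$$2^{-g/2}(-1)^{k\cdot l}\exp\Big(-\frac\pi2\big[k\cdot Yk+(l-Xk)\cdot Y^{-1}(l-Xk)\big]\Big).\tag{4}$$
The bracket is the squared Hodge norm of $(k,l)$.

We use two facts about the analytic wave front set $WF_A\supset WF$ [Hö, §8.4 and Theorem 8.5.6].

* **(W1)** If the Fourier coefficients of a distribution $u$ on a torus decay exponentially in an open cone, then $WF_A(u)$ has no covector in that cone.
* **(W2)** Let $q\in\operatorname{supp}u$. If $\phi$ is real-valued and analytic near $q$, $d\phi(q)\ne0$, and $\phi\le\phi(q)$ on $\operatorname{supp}u$ near $q$, then $(q,d\phi(q))\in WF_A(u)$.

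## 3. Proof of Theorem 1

### 3.1. Reduction to one conformal class

This step is that of [CPS]. We have $\lambda_M(\alpha)=\|\alpha\|_{L^2}^2/\operatorname{area}(M)+O(|\alpha|^4)$, and $\Lambda$ has covolume one for the Hodge norm. So the areas agree and $A$ is a Hodge isometry. Orient $M'$ so that $A$ preserves the intersection form. Then $A$ commutes with the Hodge star, and by Torelli's theorem $\pm A$ is induced by a biholomorphism.

Since $\lambda$ is even, we may assume that there is one Riemann surface $M$ with two area forms $\mu,\mu'$ whose ground state energies agree near $0$. Rescale both to have total area one. We must prove that $\mu'=\mu$, or that $M$ has a hyperelliptic involution $\iota$ and $\iota^*\mu'=\mu$.

### 3.2. Fourier coefficients of the area form

For $m\in\Lambda\setminus0$ define a sesquilinear form on $V$ by
$$B_m(\eta,\eta')=i\int_Me_m\,\eta\wedge\bar\eta' .$$
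Since $\partial e_m=\omega_me_m$, Stokes' theorem gives $B_m(\omega_m,\cdot)=0$. Call $m$ *good* if $B_m$ has the largest possible rank, $g-1$.

**Proposition 5.** *If $m$ is good, then $|\hat\mu(m)|=|\hat\mu'(m)|$.*

*Proof.* For $\theta=a+b$ with $a\in V$ and $b\in\bar V$, put
$$L_\theta=2i(\bar\partial+b)(\partial+a)=-2i(\partial+a)(\bar\partial+b).$$
This is an elliptic operator of index zero from functions to 2-forms. The family $\mu^{-1}L_\theta$ is holomorphic in $\theta$, and equals $(d+i\alpha)^*(d+i\alpha)$ at $\theta=i\alpha$. Integration by parts gives
$$Q_\theta(u,v):=\int vL_\theta u=2i\int(\partial u+au)\wedge(\bar\partial v-bv)=2i\int(\partial v-av)\wedge(\bar\partial u+bu).\tag{5}$$

*Continuation along $V$.* For $a\in V$, the constants lie in the kernels of $L_a$ and of its transpose. Let $V^0$ be the set of $a$ with $\ker L_a=\mathbb C$. Regard $L_a$ as a Fredholm map from functions modulo constants to forms of integral zero. It is invertible at $a=0$. So $V\setminus V^0$ is a proper analytic subset, and $V^0$ is connected and dense.

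For $a\in V^0$, zero is an algebraically simple eigenvalue of $\mu^{-1}L_a$, because $\int\mu\neq0$. It therefore extends to a holomorphic eigenvalue of $\mu^{-1}L_\theta$ for $\theta$ near $a$ in $V\oplus\bar V$. The same holds for $\mu'$. The two germs agree at $a=0$ by hypothesis, hence at every point of $V^0$.

*The double point.* Put $\omega=\omega_m$ and $e=e_m$. By (5), $L_\omega$ kills $1$ and $\bar e$, and its transpose kills $1$ and $e$.

Suppose $L_\omega u=0$. Then $\eta=(\partial+\omega)u$ is holomorphic and $e\eta=\partial(eu)$, so $B_m(\eta,\cdot)=0$. Since $m$ is good, $\eta=c\omega$ for a constant $c$. Thus $\partial(e(u-c))=0$, and $u\in\operatorname{span}(1,\bar e)$. Both kernels therefore have dimension two.

The pairing $\int uv\,\mu$ between them has matrix
$$\Gamma=\begin{pmatrix}1&\overline{\hat\mu(m)}\\ \hat\mu(m)&1\end{pmatrix}.$$
It is invertible because $|\hat\mu(m)|<1$. So zero is a semisimple double eigenvalue of $\mu^{-1}L_\omega$.

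For $\theta=\omega+\dot a+\dot b$, formula (5) gives
$$Q_\theta(1,1)=-2i\int(\omega+\dot a)\wedge\dot b,\qquad Q_\theta(\bar e,e)=-2i\int\dot a\wedge(\bar\omega+\dot b),$$
$$Q_\theta(\bar e,1)=-2i\int\bar e\,\dot a\wedge\dot b,\qquad Q_\theta(1,e)=-2i\int e\,\dot a\wedge\dot b.$$
By first-order perturbation theory, the two eigenvalues near zero are those of a holomorphic $2\times2$ matrix
$$\Gamma^{-1}\operatorname{diag}(x,y)+O(|\theta-\omega|^2),\qquad x=-2i\int\omega\wedge\dot b,\quad y=-2i\int\dot a\wedge\bar\omega .$$

Since $V^0$ accumulates at $\omega$, the matrices for $\mu$ and $\mu'$ share an eigenvalue on a nonempty open set of $\theta$. So the resultant of their characteristic polynomials vanishes identically near $\omega$. Let $\theta\to\omega$ along a direction with $xy\ne0$. It follows that the polynomials
$$(x-\lambda)(y-\lambda)-|\hat\mu(m)|^2\lambda^2,\qquad (x-\lambda)(y-\lambda)-|\hat\mu'(m)|^2\lambda^2$$
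have a common root. This root is nonzero, and subtraction finishes the proof. ∎

Let $\omega\in V$ have simple zeros, and choose $m_j$ as in (2). By (3), $t_jB_{m_j}$ tends to the form
$$\pi\sum_{\omega(p)=0}[\,i\eta\wedge\bar\eta'/\omega\,]_p .$$
This form is positive semidefinite. Its kernel consists of the forms vanishing at all zeros of $\omega$, so it is $\mathbb C\omega$. Hence $m_j$ is good for large $j$. Proposition 5, formula (3) and the positivity of $\mu,\mu'$ now give
$$\sum_{\omega(p)=0}[(\mu-\mu')/\omega]_p=0\quad\text{for every $\omega\in V$ with simple zeros.}\tag{6}$$

### 3.3. Non-hyperelliptic surfaces

A general tangent hyperplane to the canonical curve is simply tangent at exactly one point. So for a dense set of $p\in M$ there is $\omega_0\in V$ with a double zero at $p$ and all other zeros simple.

Choose $\eta\in V$ with $\eta(p)\ne0$, apply (6) to $\omega_0+s\eta$, and let $s\downarrow0$. The two zeros near $p$ carry positive weights asymptotic to a constant times $s^{-1/2}$. The other weights stay bounded. Hence $\mu(p)=\mu'(p)$, and so $\mu=\mu'$.

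### 3.4. Hyperelliptic surfaces

Write $M$ as $y^2=P(x)$ with $\deg P=2g+2$. Take $p_0$ to be a Weierstrass point, so that $e_m\circ\iota=\bar e_m$. Write $\nu(p)$ for the density of a 2-form $\nu$ relative to $|dx/y|^2$.

Choose points $p_i=(x_i,y_i)$, $1\le i\le g-1$, with distinct finite $x_i$ and $y_i\neq0$. Put $R=\prod(x-x_i)$ and $\omega=R\,dx/y$. The zeros of $\omega$ are the $p_i$ and $\iota p_i$. At either of these two points $p$,
$$[\nu/\omega]_p=w_i\,\nu(p),\qquad w_i=|y_iR'(x_i)|^{-1}.$$

Split $\mu=\mu_++\mu_-$ into its even and odd parts under $\iota$. Then (6) reads $\sum w_i(\mu_+-\mu'_+)(p_i)=0$. This gives $\mu_+=\mu'_+$: immediately if $g=2$, and by letting $p_2\to p_1$ if $g\ge3$.

Consider the odd forms
$$f_1=\mu-\mu'=\mu_--\mu'_-,\qquad f_2=\mu-\iota^*\mu'=\mu_-+\mu'_- .$$
We must show that one of them vanishes. Since $\hat\mu_+$ is real and $\hat\mu_-$ is imaginary, Proposition 5 says that
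$$\hat f_1(m)\hat f_2(m)=0\quad\text{for all good }m.\tag{7}$$

Fix $k\in\Lambda$ and write $e_k(p_i)=e^{i\varphi_i}$. For $\eta=R_\eta\,dx/y$, the limit of $t_jB_{m_j+k}(\eta,\eta')$ is
$$4\pi\sum_i w_i\cos\varphi_i\;R_\eta(x_i)\overline{R_{\eta'}(x_i)} .$$
This form has rank $g-1$ if no $\cos\varphi_i$ vanishes. In that case (3) and (7) give
$$\Big(\sum_iw_if_1(p_i)\sin\varphi_i\Big)\Big(\sum_iw_if_2(p_i)\sin\varphi_i\Big)=0.$$

For $(p_i)$ outside a countable union of proper real-analytic subsets, Kronecker's theorem shows that the vectors $(e_k(p_i))_i$, $k\in\Lambda$, are dense in $U(1)^{g-1}$. One of the two linear forms in the $\sin\varphi_i$ then vanishes identically. By continuity, $f_1(p_i)f_2(p_l)=0$ for all $i,l$ and all choices of points.

If $g\ge3$, the points $p_1,p_2$ vary independently, so $f_1=0$ or $f_2=0$. If $g=2$, we learn only that $f_1$ vanishes wherever $f_2$ does not.

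### 3.5. Genus two

Suppose $f_2\not\equiv0$. Choose a non-Weierstrass point $p_*$ with $f_2(p_*)\ne0$ and $e_k(p_*)^4\ne1$ for all $k\in\Lambda\setminus0$. Then $f_1$ vanishes near $p_*$ and $\iota p_*$. Consider the real plane
$$\Pi=\{m\in E:\ \omega_m(p_*)=0\}.$$

*The support of $\hat f_1$ is sparse near $\Pi$.* For $m\in\Lambda$ in a small conic neighbourhood of $\Pi\setminus0$, let $p(m)$ be the zero of $\omega_m$ near $p_*$, and put $\zeta(m)=e_m(p(m))$. Fix $\eta\in V$ with $\eta(p_*)\ne0$. By (1),
$$\hat f_2(m)=c_1(m)\operatorname{Im}\zeta(m)+O(|m|^{-2}),\qquad B_m(\eta,\eta)=c_2(m)\operatorname{Re}\zeta(m)+O(|m|^{-2}),$$
where $|c_1(m)|\asymp|c_2(m)|\asymp|m|^{-1}$.

If $\hat f_1(m)\ne0$, then (7) shows that $\hat f_2(m)=0$ or $B_m=0$. In both cases $\zeta(m)^4=1+O(|m|^{-1})$.

For fixed $k$, the points $p(m+k)$ and $p(m)$ are at distance $O(|m|^{-1})$, and $p(m)$ is a critical point of $e_m$. Hence
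$$\zeta(m+k)=\zeta(m)\,e_k(p(m))+O(|m|^{-1}).$$
By the choice of $p_*$, for each $r>0$ there is a set $\Omega$, consisting of all sufficiently large points of a conic neighbourhood of $\Pi\setminus0$, such that
$$m\in\Omega,\quad\hat f_1(m)\ne0,\quad0<|k|\le r\quad\Longrightarrow\quad\hat f_1(m+k)=0.\tag{8}$$

*Exponential decay.* The $e_k$ are the restrictions to $M$ of the characters of the Jacobian, in which $M$ is embedded as a translate of the theta divisor. A suitable translate of $\|\vartheta\|^2$ vanishes on $M$. By (4) we obtain a relation $\sum_k\psi_ke_k=0$ on $M$, with $\psi_0=1$ and with $\psi_k$ of Gaussian decay. Thus
$$\hat f_1(m)=-\sum_{k\ne0}\psi_k\hat f_1(m+k).\tag{9}$$

Choose $r$ with $\sum_{|k|>r}|\psi_k|e^{|k|}\le\frac12$, and take the corresponding $\Omega$. Put
$$d(m)=\operatorname{dist}(m,E\setminus\Omega),\qquad C_N=\sup_m|\hat f_1(m)|\,e^{\min(d(m),N)}<\infty .$$
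By (8) and (9), $C_N\le\max(\|f_1\|_{L^1},C_N/2)$. Letting $N\to\infty$ gives $|\hat f_1(m)|\le\|f_1\|_{L^1}e^{-d(m)}$.

Regard $f_1$ as a measure on the Jacobian. By (W1), $WF_A(f_1)$ has no covector in $\Pi\setminus0$.

*Conclusion.* Suppose $f_1\not\equiv0$. Its support is a nonempty proper closed subset of $M$, so some coordinate disc in the complement touches it at a point $q$. The defining function of this disc gives an analytic $\phi$ on $M$ near $q$, with $d\phi(q)\ne0$ and $\phi\le\phi(q)$ on the support.

Since $q\ne p_*,\iota p_*$, the restriction map $\Pi\to T_q^*M$ is an isomorphism. So $\phi$ extends analytically to a neighbourhood of $q$ in the Jacobian, with $d\phi(q)\in\Pi\setminus0$. This contradicts (W2). Theorem 1 is proved. ∎

## 4. The determinant at large complex flux

Let $g\ge2$. From now on give $E$ the inner product $(\cdot,\cdot)=\pi^{-1}\langle\cdot,\cdot\rangle_{L^2}$, extended bilinearly to $E\otimes\mathbb C$. Embed $H$ in $E$ by $(\xi,h)=\int_h\xi$. A point $\theta\in E\otimes\mathbb C$ defines the character $h\mapsto e^{(\theta,h)}$ in $T_{\mathbb C}=\operatorname{Hom}(H,\mathbb C^*)$. We write $\xi=\operatorname{Re}\theta$. The letters $C,\delta$ denote positive constants that may change.

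### 4.1. A formula for the determinant

Let $D(\chi)$ be the zeta-regularised determinant of $\Delta_\chi$ for $\chi\ne1$, and put $D(1)=0$. Identify $T$ with $\operatorname{Pic}^0(M)$ by $\chi\mapsto L_\chi$. The resulting complex structure $J$ on $E$ is, up to sign, the Hodge star.

We use the bosonization formula ([ABMNV], [F, Theorems 5.9 and 5.11]; see the statement in [W, §1]) for the bundle $K\otimes L_\chi$, where $K$ is the canonical bundle. For the Arakelov metric, for $\chi\ne1$, and for a basis $\phi_1,\dots,\phi_{g-1}$ of $H^0(K\otimes L_\chi)$, it reads
$$D(\chi)\,\frac{\|\det\phi_i(p_l)\|^2}{\det\langle\phi_i,\phi_l\rangle}=c\prod_{i<l}G(p_i,p_l)^2\;\|\vartheta\|^2\Big(L_\chi+\kappa-\sum p_i\Big).$$
Here $c>0$ is independent of $\chi$ and of the $p_i$, and $\kappa$ is the Riemann theta characteristic. The Arakelov Green function $G$ is positive and real-analytic off the diagonal. Near the diagonal, $G^2$ is $|z-w|^2$ times a positive smooth function. We have used that the nonzero Dolbeault spectrum of $K\otimes L_\chi$ is the spectrum of $\Delta_\chi$.

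Integrate over $M^{g-1}$. The fraction on the left integrates to $(g-1)!$. By Polyakov's formula, passing to another conformal metric multiplies $D$ by a constant independent of $\chi$. Hence, for the given metric,
$$D=\|\vartheta\|^2*\sigma .$$
Here $\sigma$ is the push-forward, under $(p_i)\mapsto\sum p_i-\kappa$, of
$$W=\text{const}\cdot\prod_{i<l}G(p_i,p_l)^2\prod_i dA_{\rm Ar}(p_i).$$
It is a positive measure on the theta divisor $\Theta$, with real-analytic density on a Zariski-open subset.

By (4), $D$ extends holomorphically to $T_{\mathbb C}$. Absorbing a positive constant into $\sigma$, we have
$$D(\theta)=\sum_{h\in H}s(h)\,e^{-|h|^2/2+(\theta,h)},\qquad s(h)=q(h)\int e^{-i(\alpha,h)}d\sigma(\alpha),\tag{10}$$
where $q(h)=\pm1$ depends only on $h$ modulo $2H$. Since $s$ is bounded,
$$|\nabla^kD(\theta)|\le C_k(1+|\xi|)^ke^{|\xi|^2/2}.\tag{11}$$
Cauchy's estimate gives
$$|s(h)|\,e^{|h|^2/2}\le\max_{\operatorname{Re}\theta=h}|D(\theta)|.\tag{12}$$

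### 4.2. No cancellation in any direction

**Lemma 6.** *For every $\xi\in E\setminus0$ there are $t_j\to\infty$ and $h_j\in H$ with $h_j-t_j\xi\to0$ and $|s(h_j)|\ge t_j^{-g}$.*

*Proof.* The character $h$ takes the value $e_m(p)$ at $\mathcal O(p-p_0)$, where $m$ is, up to sign, Poincaré dual to $h$. Hence
$$|s(h)|=\Big|\int_{M^{g-1}}\prod_ie_m(p_i)\,W\Big| .$$
Let $\omega$ correspond to $\xi$ under the linear extension of $h\mapsto\omega_m$, and take the sequence (2). Up to $O(t_j^{-\infty})$, the integral localises near tuples of zeros of $\omega$.

At a zero $p$ of order $N-1$, where $N=N_p$, choose a coordinate with $2\operatorname{Im}\int_p\omega=\operatorname{Re}z^N$. Then $e_{m_j}=u_j\exp(it_j\operatorname{Re}z^N)$ with $u_j\to1$ in $C^\infty$.

Integrals with this homogeneous phase have asymptotic expansions obtained by integrating the Taylor series of the amplitude term by term. The remainders are controlled by finitely many derivatives, so we may expand in each variable in turn. The monomial $z^a\bar z^b$ contributes $I(a,b)\,t^{-(a+b+2)/N}$, where $I(a,b)$ is the corresponding Abel-summed integral over $\mathbb C$. Rotation by $N$-th roots of unity shows that $I(a,b)=0$ unless $a\equiv b\pmod N$. With $\beta=(a+1)/N$,
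$$I(a,a)=2\pi\int_0^\infty J_0(r^N)\,r^{2a+1}dr=\frac{4^\beta\pi\,\Gamma(\beta)}{N\,\Gamma(1-\beta)}>0\qquad(0\le a\le N-2).$$

Consider a tuple in which each zero $p$ occurs $r_p$ times. Near it, $W$ is a positive smooth density times a product of squared moduli of Vandermonde determinants, one for each $p$. The tuple therefore contributes $(\gamma+o(1))\,t_j^{-\ell}$ for some constant $\gamma$, where
$$\ell=\sum_p\frac{r_p(r_p+1)}{N_p}.$$
If every $r_p\le N_p-1$, only the diagonal terms of the Vandermonde expansions survive, and $\gamma>0$.

Every tuple minimising $\ell$ has this property. Indeed, if $r_p\ge N_p$, removing one point from $p$ lowers $\ell$ by $2r_p/N_p\ge2$. Since $\sum(N_p-1)=2g-2>g-1$, another zero $p'$ has $r_{p'}<N_{p'}-1$. Adding the point there raises $\ell$ by less than $2$.

So all leading contributions are positive, and their exponent satisfies $\ell\le\sum r_p=g-1$. ∎

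### 4.3. Three auxiliary lemmas

A *tube* is a set $\{\theta:\xi\in\xi_0+\mathcal C\}$, where $\mathcal C$ is a nonempty open convex cone. A function is *negligible* on a tube if it is $O(e^{|\xi|^2/2-\delta|\xi|})$ there. Given finitely many distinct monomials $e^{(\theta,k)}$, every tube contains a tube on which one of them exceeds all the others by a factor $e^{\delta|\xi|}$.

**Lemma 7.** *On no tube is $D$ negligible. The same holds for $\partial_vD$, for every nonzero $v\in E\otimes\mathbb C$.*

*Proof.* Otherwise Cauchy's estimate would make $s(h)$, respectively $(v,h)s(h)$, exponentially small on $\xi_0+\mathcal C$. This contradicts Lemma 6 for any $\xi\in\mathcal C$ with $(v,\xi)\ne0$. ∎

**Lemma 8.** *Let $f\not\equiv0$ be holomorphic on a tube and algebraic over the rational functions on $T_{\mathbb C}$. On a smaller tube,*
$$f=c\,e^{(\theta,k)}\big(1+O(e^{-\delta|\xi|})\big)\qquad\text{with }c\ne0,\ k\in H\otimes\mathbb Q .$$

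*Proof.* Take an irreducible equation for $f$ with Laurent polynomial coefficients. Shrink the tube so that its leading and constant coefficients each have a dominant monomial. Then $f$ has no zeros, and $\log|f|=O(1+|\xi|)$.

Translations by $2\pi i\Lambda$ permute the finitely many roots, so $f$ is periodic under a finite-index sublattice. Hence
$$\log f=(\theta,k)+\sum_la_le^{(\theta,l)},$$
where $k$ is rational and $l$ runs over a lattice. The Fourier coefficients of the real part give
$$a_le^{(\xi,l)}+\bar a_{-l}e^{-(\xi,l)}=O(1+|\xi|).$$
Thus $a_l=0$ unless $(\cdot,l)\le0$ on $\mathcal C$. On a strictly smaller cone the remaining $l$ satisfy $(\xi,l)\le-\delta|\xi||l|$. So the nonconstant terms sum to $O(e^{-\delta|\xi|})$ on a smaller tube. ∎

Call a complex measure on an abelian variety *divisorial* if it is a finite sum of measures of the following kind: a real-analytic density on a smooth Zariski-open subset of an irreducible hypersurface whose Gauss map is dominant. This class is preserved by linear combinations, translations, and pull-back under isogenies.

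The Gauss map of $\Theta$ is dominant, so $\sigma$ is divisorial. Since $q$ is $2H$-periodic, the distribution
$$S=\sum_hs(h)e^{i(\alpha,h)}$$
is a linear combination of translates of $\sigma$ by 2-torsion points. Thus $S$ is a nonzero divisorial measure.

**Lemma 9.** *Let $u\neq0$ be divisorial and let $\mathcal C$ be a nonempty open cone. Then one of the hypersurfaces of $u$ has a nonempty smooth open piece $U$ on which the Gauss map is a submersion, and over every point of which $WF(u)$ meets $\mathcal C$.*

*Proof.* Combine the terms carried by the same hypersurface, and delete the intersections of distinct hypersurfaces. Smooth Zariski-open subsets of an irreducible hypersurface are connected. So one of the analytic densities is nonzero on a dense open set, and there $WF(u)$ is the full conormal bundle. By dominance, the conormal planes meet $\mathcal C$ over a nonempty open subset. The Gauss map is a submersion on a dense open part of that subset. ∎

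## 5. Proof of Theorem 2

The heat invariants show that $M'$ also has genus $g$. Primes denote the objects attached to $M'$.

### Step 1. The matching of spectra is algebraic

Sorting the heat trace by homology class gives
$$Z_t(\chi)=\operatorname{Tr}e^{-t\Delta_\chi}=\sum_{h\in H}\chi(h)K_h(t).$$
Here $K_h(t)$ is the integral, over a fundamental domain, of the heat kernel of the homology cover at $(x,hx)$. The Gaussian bound [CLY] gives $0\le K_h(t)\le Ct^{-1}e^{-\delta|h|^2/t}$ for $t\le1$.

Let $P_L(\chi)$ be the class of the function $t\mapsto Z_t(\chi)$ on $(0,1]$, modulo functions that are $O(e^{-L/t})$. Only finitely many $h$ contribute to it. So $P_L$ is a Laurent polynomial on $T_{\mathbb C}$ with values in a finite-dimensional vector space.

*Claim: $P_L$ has generic rank $2g$ for all large $L$.*

The kernels of $dP_L$ over the field of rational functions decrease with $L$. If the claim fails, some nonzero vector field $v$ with Laurent polynomial coefficients kills every $P_L$. For each $\chi\in T$ we then have $(vZ_t)(\chi)=O(e^{-L/t})$ for every $L$.

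By Duhamel's formula, $(vZ_t)(\chi)=-t\sum c_ne^{-t\lambda_n}$, where $\lambda_n$ are the eigenvalues and $c_n=O(1+\lambda_n)$. As a function of $z=1/t$, this is holomorphic and polynomially bounded on $\operatorname{Re}z\ge1$. It decays faster than every exponential along the real axis, so it vanishes by the Phragmén–Lindelöf principle.

For $\chi\ne1$ we have $v\log D=-\int_0^\infty vZ_t\,dt/t$. Therefore $vD\equiv0$. Write $v=\sum_k e^{(\theta,k)}v_k$ with constant vectors $v_k\ne0$, and pass to a tube where one monomial dominates. By (11), the corresponding $\partial_{v_k}D$ is negligible. This contradicts Lemma 7 and proves the claim.

Fix $L$ large enough for both surfaces, and view $P_L,P'_L$ as maps to one finite-dimensional space. The Zariski closures of their images are irreducible of dimension $2g$. A subset of $T$ of positive measure is Zariski dense, so the hypothesis forces these closures to coincide. Over a Zariski-open subset of this variety, both maps are finite unramified coverings.

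Countably many local branches of $(P'_L)^{-1}\circ P_L$ therefore account for almost every $\chi$ in the hypothesis. One of them, $\Phi$, is an algebraic local biholomorphism such that $\Phi(\chi)$ is unitary and
$$\operatorname{Spec}(M,\chi)=\operatorname{Spec}(M',\Phi(\chi))\tag{13}$$
for all $\chi$ in a subset of $T$ of positive measure. By analyticity,
$$D=D'\circ\Phi.\tag{14}$$
It remains to show that $\Phi$ is induced by an isomorphism $A$ as in Theorem 1.

### Step 2. Continuation to infinity

Outside an algebraic hypersurface of $T_{\mathbb C}$, the germ $\Phi$ continues along every path with values in $T'_{\mathbb C}$, and (14) persists. The complement of this hypersurface is connected and contains the image of a tube. Continue $\Phi$ to that tube and lift it to $E'\otimes\mathbb C$.

Apply Lemma 8 to the multiplicative coordinates of $\Phi$, and to its Jacobian determinant, which is also algebraic. On a smaller tube,
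$$\Phi(\theta)=A\theta+c+\varepsilon(\theta),\qquad\varepsilon=O(e^{-\delta|\xi|}),\qquad|\det d\Phi|\ge e^{-C|\xi|}.\tag{15}$$
Here $A:E\to E'$ is linear, and rational with respect to $\Lambda$ and $\Lambda'$. After shrinking again, the first two derivatives of $\Phi$ are bounded.

### Step 3. $A$ is an isometry and $c$ is imaginary

Fix $\xi\ne0$ in the cone of the tube. By Lemma 6, (12), (14), and (11) for $D'$,
$$t_j^{-g}e^{|h_j|^2/2}\le\exp\big(|Ah_j|^2/2+Ct_j\big).$$
Hence $|\xi|\le|A\xi|$. In particular $A\xi\ne0$.

For the reverse inequality, apply Lemma 6 on $M'$ to $A\xi$, obtaining a new sequence $t_j$. Put $\theta_j=\Phi(t_j\xi)$ and $\xi_j=\operatorname{Re}\theta_j=t_jA\xi+O(1)$. Define entire functions
$$F_j(w)=D'(\theta_j+w)\exp\big(-|\xi_j|^2/2-(\xi_j,w)\big).$$
By (11), $|F_j(w)|\le Ce^{|w|^2/2}$. By (12) and periodicity, there is a fixed $R$ with $\max_{|w|\le R}|F_j|\ge t_j^{-g}$. The three-circles theorem, with radii $r<R<2R$, gives
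$$\log\max_{|w|\le r}|F_j|\ge-C\log t_j\,\log(2R/r).$$

By (15) and the inverse function theorem, the image under $\Phi$ of the unit ball about $t_j\xi$ contains the ball of radius $r=e^{-Ct_j}$ about $\theta_j$. So by (14), somewhere on that unit ball
$$\log|D|\ge t_j^2|A\xi|^2/2-Ct_j\log t_j .$$
Comparison with (11) gives $|A\xi|\le|\xi|$.

Thus $|A\xi|=|\xi|$ on an open set, and $A$ is an isometry. Use $A$ to identify $E'$ with $E$. The lattices $\Lambda,\Lambda'$ are then commensurable. By (11), (14) and (15),
$$D(\theta)-D'(\theta+c)=O\big(e^{|\xi+\operatorname{Re}c|^2/2-\delta|\xi|}\big).\tag{16}$$

If $\operatorname{Re}c\ne0$, shrink the tube so that either $(\xi,\operatorname{Re}c)\le-\delta|\xi|$ or $(\xi,\operatorname{Re}c)\ge\delta|\xi|$ throughout. In the first case $D$ is negligible. In the second, $D'$ is negligible on the translated tube. Both contradict Lemma 7, so $\operatorname{Re}c=0$.

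### Step 4. The complex structures and lattices agree

Let $S''$ be the translate of $S'$ with Fourier coefficients $s'(h)e^{(c,h)}$. Pull $S$ and $S''$ back to $E/2\pi(\Lambda\cap\Lambda')$. By (16) and Cauchy's estimate, the Fourier coefficients of $S-S''$ decay exponentially in an open cone $\mathcal C$. By (W1),
$$WF(S-S'')\ \text{has no covector in }\mathcal C.\tag{17}$$

Apply Lemma 9 to $S$, obtaining a piece $U$ of a $J$-complex hypersurface. By (17), $U\subset\operatorname{supp}S''$, which lies in a finite union of $J'$-complex hypersurfaces. The singular locus of that union has smaller dimension than $U$. So a nonempty open part of $U$ is also a $J'$-complex hypersurface.

The normal planes of this part are invariant under both $J$ and $J'$. Both structures are orthogonal, so $J'=\pm J$ on each such plane. Since the Gauss map is a submersion, the union of these planes has interior. It lies in $\ker(J-J')\cup\ker(J+J')$, and hence $J'=\pm J$ on all of $E$.

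Now $S-S''$ is divisorial for $J$. By (17) and Lemma 9 it vanishes. So (10) gives $D(\theta)=D'(\theta+c)$ for all $\theta$.

On $iE$, the zeros of $D$ are exactly $2\pi i\Lambda$, and those of $D'$ are exactly $2\pi i\Lambda'$. It follows that $\Lambda=\Lambda'$ and $c\in2\pi i\Lambda$. Changing the lift of $\Phi$, we may take $c=0$. Then $D=D'$.

### Step 5. The error vanishes

We now have $D(\theta+\varepsilon(\theta))=D(\theta)$. Suppose $\varepsilon\not\equiv0$. As $h$ runs over a basis of $H$, the functions $e^{(\varepsilon,h)}-1$ are algebraic. By Lemma 8, on a smaller tube,
$$\varepsilon(\theta)=e^{(\theta,k)}\big(v+O(e^{-\delta|\xi|})\big)$$
for some $k$ and some constant vector $v\ne0$. Taylor's formula and (11) give
$$0=dD(\theta)\,\varepsilon+O\big(|\varepsilon|^2(1+|\xi|)^2e^{|\xi|^2/2}\big).$$
Divide by $e^{(\theta,k)}$. Since $\varepsilon$ is exponentially small, $\partial_vD$ is negligible, contradicting Lemma 7.

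So $\varepsilon\equiv0$. By analytic continuation, the original germ $\Phi$ is induced by $A$. By (13) and analyticity of the heat trace in $\chi$, we have $Z_t(\chi)=Z'_t(A\chi)$ on all of $T$. In particular $\lambda_M=\lambda_{M'}\circ A$.

Finally, $A$ maps $\Lambda$ onto $\Lambda'$, preserves the Hodge inner product, and preserves the Hodge star up to sign. It therefore preserves the intersection form up to sign, and Theorem 1 applies. ∎

## 6. Proof of Theorem 4

Choose a smooth function $b\ge0$ that is not symmetric about any point, and for which $\{b>0\}$ is an interval with closure in $(0,1)$. Let $I=\{0,1,3\}\subset\mathbb Z/6$. On $(\mathbb R/6\mathbb Z)\times(\mathbb R/\mathbb Z)$ take the metrics
$$\rho_\pm(x)(dx^2+dy^2),\qquad\rho_\pm(x)=1+\sum_{j\in\pm I}b(x-j).$$
Scaling $b$ makes them as close to flat as we like.

*The spectra agree.* For a character $(e^{i\beta_1},e^{i\beta_2})$, separation of variables leads to
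$$-u''+k^2u=\lambda\rho_\pm u,\qquad u(x+6)=e^{i\beta_1}u(x),\qquad k\in\beta_2+2\pi\mathbb Z .$$
Let $X,Y\in SL_2(\mathbb R)$ be the transfer matrices across a unit cell with and without a bump. The two monodromy matrices are words in $X,Y$ that are reverses of each other, up to cyclic permutation.

By Fricke's theorem (see [Ho]), the trace of a word is a polynomial in $\operatorname{tr}X$, $\operatorname{tr}Y$ and $\operatorname{tr}XY$. These three traces are the same for $(X^{\mathsf T},Y^{\mathsf T})$. So a word and its reverse have equal traces.

If $\beta_1\notin\pi\mathbb Z$, the eigenvalues for each $k$ are simple, and they are exactly the $\lambda$ at which the monodromy has trace $2\cos\beta_1$. So the spectra agree, with multiplicities. By continuity of the eigenvalues they agree for every character.

*The metrics are not isometric.* An isometry would be conformal, hence affine. Its linear part is a similarity preserving a lattice, hence orthogonal. It must carry $\rho_+$ to $\rho_-$, so it acts on the first coordinate by $x\mapsto\pm x+c$.

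The minus sign would make $b$ symmetric. The plus sign would make $-I$ a translate of $I$. But the cyclic sequences of gaps of these sets are $(1,2,3)$ and $(3,2,1)$, which are different. ∎
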